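\documentclass[11pt, reqno]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\rho}{\varrho}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bL}{\mathbf{L}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\FillVol}{FillVol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Spherical minimal fillings}
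\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a ball of radius \(\rho<\pi/2\) in the round \(n\)-sphere is the unique minimal filling of its boundary whenever \(\tan^2\rho\leq (n+1)/30\). This proves the minimal filling conjecture of Burago and Ivanov for spherical caps of any given radius less than \(\pi/2\) in all sufficiently high dimensions. We also show that Gromov's filling volume conjecture is true up to a factor of three in every dimension. No assumption is made on the topology or the orientability of the fillings.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A compact Riemannian manifold is a minimal filling if no manifold with the same boundary, and with boundary distances at least as large, has smaller volume. This notion is due to Gromov \cite{gromov}, who conjectured that the round hemisphere \(S^n_+\) is a minimal filling. Burago and Ivanov conjectured more generally that every simple manifold is the unique minimal filling of its boundary; see \cite[Conjectures~1.6 and~1.6\(^+\)]{ivanov-icm}.

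The second conjecture is known for domains in Euclidean space \cite{gromov} and in negatively curved symmetric spaces \cite{bcg}, and for small perturbations of these \cite{bi-flat, bi-hyp, ruan}. The remaining space form has resisted. Domains in the open hemisphere are boundary rigid by a theorem of Michel \cite{michel}, but Ivanov's survey \cite[Section~1.3]{ivanov-icm} singles them out as boundary rigid manifolds that are not known to be minimal fillings. To our knowledge, the only ones known to minimize among all fillings are the very small domains to which the perturbation theorem of \cite{bi-flat} applies after rescaling. In dimension two, more is known if the filling is required to be a disc \cite{pu, ivanov-disc} or to have genus one \cite{bcik}.

In this article we prove the conjecture of Burago and Ivanov for all domains in \(S^n_+\) that stay at distance at least \(\sqrt{30/(n+1)}\) from the equator. We also determine the filling volume of the equator itself up to a universal factor.

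\subsection{Minimal fillings in the sphere}
Throughout, \(n\geq 2\) and \(d\) is the distance of the unit sphere \(S^n\). A \textit{domain} is a compact connected \(n\)-dimensional submanifold of \(S^n\) with non-empty smooth boundary.

\begin{definition}\label{def:filling}
Let \(D\) be a domain. A \textit{filling} of \(\partial D\) is a compact connected Riemannian \(n\)-manifold \(X\) with \(\partial X=\partial D\) such that \(d_X(y,y')\geq d(y,y')\) for all \(y\), \(y'\in\partial D\).
\end{definition}

We allow \(X\) to be non-orientable. Usually one compares \(d_X\) with the intrinsic distance of \(D\). Since the latter is at least \(d\), our class of competitors contains the usual one.

\begin{theorem}\label{thm:caps}
Let \(D\subset S^n\) be a domain contained in a closed ball of radius \(\rho<\pi/2\), where
\[
\tan^2\rho\leq \frac{n+1}{30}.
\]
Then every filling \(X\) of \(\partial D\) satisfies \(\vol(X)\geq \vol(D)\). If equality holds, then there is a Riemannian isometry \(X\to D\) that fixes the boundary.
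\end{theorem}

Thus a cap of any radius \(\rho<\pi/2\) is a unique minimal filling as soon as \(n\geq 30\tan^2\rho\). Without the restriction on the radius, we lose only a factor that depends neither on the domain nor on the dimension.

\begin{theorem}\label{thm:all-domains}
Let \(D\subset S^n\) be a domain contained in an open hemisphere. Then every filling \(X\) of \(\partial D\) satisfies \(\vol(X)\geq \frac{1}{32}\vol(D)\).
\end{theorem}

\subsection{The filling volume of the round sphere}
Let \(\FillVol(S^{n-1})\) be the infimum of the volumes of all fillings of the equator \(S^{n-1}=\partial S^n_+\). Gromov's conjecture says that it equals \(\vol(S^n_+)\). Most of the work on this question concerns \(n=2\); see \cite{bcik, zust, clz}. In higher dimensions, the only lower bound that we know from the literature comes from the minimality of the Euclidean unit ball \cite{gromov}. It reads \(\FillVol(S^{n-1})\geq \omega_n\), where \(\omega_n\) is the volume of that ball, and it misses the conjectured value by a factor asymptotic to \(\sqrt{\pi n/2}\). We remove the dependence on \(n\).

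\begin{theorem}\label{thm:third}
For every \(n\geq 2\),
\[
\tfrac13 \vol(S^n_+)\leq \FillVol(S^{n-1})\leq \vol(S^n_+).
\]
\end{theorem}

This improves on the Euclidean bound for all \(n\geq 6\). We do not prove Gromov's conjecture itself, nor the minimality of caps whose radius exceeds the bound in Theorem~\ref{thm:caps}.

Theorem~\ref{thm:third} has a consequence for Gromov's filling inequality
\[
\FillVol(M)\leq C_n\vol(M)^{n/(n-1)}
\]
for closed Riemannian \((n-1)\)-manifolds \(M\). For cycles in Euclidean space the optimal constant is of order \(n^{-1/2}\), by Almgren's theorem \cite{almgren}. No such decay is possible for \(C_n\).

\begin{corollary}\label{cor:constant}
The optimal constants in Gromov's filling inequality satisfy \(\liminf_{n\to\infty} C_n\geq 1/(6\sqrt{e})\).
\end{corollary}

\subsection{Lipschitz norms and retractions}
Our Jacobian estimate resembles an idea from Basso's work on Finsler currents \cite{basso}. In the mass axiom of Ambrosio and Kirchheim \cite{ak}, a map \(\pi\colon X\to\R^n\) is charged the product of the Lipschitz constants of its coordinates. Basso charges it \(\bL(\pi)^n\), where \(\bL\) is a single semi-norm of the whole tuple, and obtains volume densities by optimizing over linear changes of the target. For a Riemannian manifold \(X\), the semi-norm closest to our estimate is
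\[
\bL(\pi)=n^{-1/2}\esssup_{x\in X}\, \norm{d_x\pi},
\]
where \(\norm{\cdot}\) is the Hilbert--Schmidt norm. We use an analogous mass inequality pointwise, with a linear normalization that varies from point to point; see Lemma~\ref{lem:mass}. Estimating the coordinates separately would cost a factor of order \(n^{n/2}\).

Trace inequalities of this kind appear earlier in \cite{bcg} and \cite{bi-flat}; see also \cite{ivanov-lip, bcs}. From Burago and Ivanov \cite{bi-flat, bi-hyp} we take the plan of recovering a point of the model space from extended distance functions, and the device of composing this projection with a contraction of second order.

What is new here is the projection. We attach to every \(x\in X\) a function \(h_x\) on \(\R^n\), which is linear for boundary points, and we look for its best linear approximation with respect to a Gaussian measure. The covariance of this measure is the metric tensor of the hemisphere at the point to be found. The linearization of the resulting fixed point problem is governed by a symmetric matrix with trace zero. All its eigenvalues are at most \(1/2\), however far \(h_x\) is from being linear. This makes the construction global.

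\section{Basic properties of fillings}\label{sec:basic}

We identify \(S^n_+\) with the closed unit ball of \(\R^n\) by orthogonal projection, and we write \(B\) for the open unit ball. The spherical metric at \(z\in B\) is then given by the matrix
\[
\Sigma_z=(I-zz^T)^{-1}.
\]
Moreover, \(d(z,q)=\arccos\ip{z}{q}\) for all \(q\in S^{n-1}\). The cap of radius \(\rho\) about the pole corresponds to \(\{\abs{z}\leq\sin\rho\}\).

In this section, \(0<L\leq 1\), the domain \(D\) is contained in \(\{\abs{z}\leq L\}\), and \(X\) is a filling of \(\partial D\).

\begin{lemma}\label{lem:extension}
There are functions \(h_x\colon\R^n\to\R\), for \(x\in X\), with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:a} Each \(h_x\) is odd, homogeneous of degree one and \(L\)-Lipschitz.
\item\label{it:b} If \(x\in\partial X\), then \(h_x=\ip{x}{\cdot\,}\).
\item\label{it:c} For every \(q\in S^{n-1}\), the function \(x\mapsto\arcsin h_x(q)\) is \(1\)-Lipschitz on \(X\).
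\end{enumerate}
\end{lemma}

\begin{proof}
For \(q\in S^{n-1}\) we set
\[
\varphi_x(q)=\max_{y\in\partial X}\Big(\frac{\pi}{2}-d(y,q)-d_X(y,x)\Big)_+ .
\]
This is \(1\)-Lipschitz in \(x\). For all \(y\), \(y'\in\partial X\), Definition~\ref{def:filling} gives
\[
\pi=d(q,-q)\leq d(q,y)+d_X(y,x)+d_X(x,y')+d(y',-q).
\]
Hence \(\varphi_x(q)\) and \(\varphi_x(-q)\) are never both positive. For \(t\geq 0\) we put \(h_x^+(tq)=t\sin\varphi_x(q)\), and we define \(h_x(p)=h_x^+(p)-h_x^+(-p)\). Then
\[
\arcsin h_x(q)=\varphi_x(q)-\varphi_x(-q).
\]
On a geodesic space, the difference of two non-negative \(C\)-Lipschitz functions whose product vanishes is again \(C\)-Lipschitz. This proves \ref{it:c}. If \(x\in\partial X\), then the maximum defining \(\varphi_x(q)\) is attained at \(y=x\), which gives \ref{it:b}.

For \ref{it:a} it remains to see that \(h_x^+\) is \(L\)-Lipschitz. It is a supremum of Lipschitz functions of the form
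\[
f(tq)=t\cos\big(\min\{\psi(q)+r,\ \pi/2\}\big),\qquad \psi(q)=\arccos\ip{y}{q},
\]
where \(\abs{y}\leq L\) and \(r\geq 0\). The gradient of \(\psi\) on \(S^{n-1}\) has length at most one. Thus, almost everywhere on the set where \(\psi+r<\pi/2\),
\[
\abs{\nabla f}^2=1-\sin^2(\psi+r)\big(1-\abs{\nabla\psi}^2\big)\leq 1-\sin^2(\psi)\big(1-\abs{\nabla\psi}^2\big)=\abs{y}^2.
\]
The last equality is the first one in the case \(r=0\), where \(f=\ip{y}{\cdot\,}\). Outside this set \(f\) vanishes. So \(f\) is \(L\)-Lipschitz.
\end{proof}

We call an interior point \(x\in X\) \textit{regular} if, for almost every \(p\in\R^n\), the function \(x'\mapsto h_{x'}(p)\) is differentiable at \(x\). We denote its differential by \(dh(p)\in T_x^*X\). Almost every point is regular, by the theorems of Rademacher and Fubini. Property~\ref{it:c} implies that
\begin{equation}\label{eq:eikonal}
\abs{dh(p)}^2\leq\abs{p}^2-h_x(p)^2 .
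\end{equation}
The next lemma is the mass inequality described in the introduction. Determinants are taken with respect to orthonormal bases.

\begin{lemma}\label{lem:mass}
Let \(x\) be regular. Let \(P\) be a non-degenerate Gaussian vector in \(\R^n\), and let \(Y\) be a square integrable function of \(P\) with values in \(\R^n\). Then the linear map \(\beta=\E[Y\,dh(P)]\colon T_xX\to\R^n\) satisfies
\[
\abs{\det\beta}\leq \big(\det \E[YY^T]\big)^{1/2}\exp\Big(\tfrac12\,\E\big[\abs{P}^2-h_x(P)^2\big]-\tfrac n2\Big).
\]
\end{lemma}

\begin{proof}
If \(\E[YY^T]\) is singular, then so is \(\beta\). Otherwise, after a linear change of the target, we may assume that the components of \(Y\) are orthonormal in \(L^2\). Bessel's inequality and \eqref{eq:eikonal} then give
\[
\norm{\beta}^2\leq\E\,\abs{dh(P)}^2\leq \E\big[\abs{P}^2-h_x(P)^2\big].
\]
By the inequality of arithmetic and geometric means,
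\[
\abs{\det\beta}\leq\big(\norm{\beta}^2/n\big)^{n/2}\leq\exp\big(\tfrac12\norm{\beta}^2-\tfrac n2\big). \qedhere
\]
\end{proof}

\section{Gaussian linear approximation}\label{sec:gauss}

We keep the setting of Section~\ref{sec:basic}. For \(z\in B\), let \(P\) be a centered Gaussian vector with covariance \(\Sigma_z\). Its density is
\begin{equation}\label{eq:density}
\gamma_z(p)=(2\pi)^{-n/2}\sqrt{1-\abs{z}^2}\,\exp\big(-\tfrac12\abs{p}^2+\tfrac12\ip{z}{p}^2\big).
\end{equation}
We define
\begin{align*}
m(x,z)&=\E\big[\nabla h_x(P)\big]=\Sigma_z^{-1}\,\E\big[h_x(P)P\big],\\
V(x,z)&=\E\big[(h_x(P)-\ip{m(x,z)}{P})^2\big].
\end{align*}
The two expressions for \(m\) agree by Gaussian integration by parts. The first shows that \(\abs{m}\leq L\). The second shows that \(\ip{m}{\cdot\,}\) is the orthogonal projection of \(h_x\) onto the linear functions in \(L^2(\gamma_z)\). In particular,
\begin{equation}\label{eq:pythagoras}
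\E\big[h_x(P)^2\big]=\ip{\Sigma_z m}{m}+V.
\end{equation}
The maps \(m\) and \(V\) are smooth in \(z\). They and their \(z\)-derivatives are locally Lipschitz on \(X\times B\). At a regular point they can be differentiated in \(x\) under the integral sign, by dominated convergence.

\subsection{Notation}\label{sec:notation}
Fix \(x\) and \(z\), and write \(h=h_x\). We choose an orthonormal basis such that \(z=ae_1\) with \(a\geq0\), and we put
\[
c=\frac{1}{\sqrt{1-a^2}},\qquad s=ac,\qquad\text{so that}\quad c^2=1+s^2 .
\]
Vectors are written as \(\xi=(\xi_1,\xi')\). Then \(P=\Sigma_z^{1/2}G=(cG_1,G')\) for a standard Gaussian vector \(G\). We regard the error
\[
g=h(P)-\ip{m}{P}
\]
as a function of \(G\), and derivatives of \(g\) refer to this variable. Derivatives of \(h\) are always evaluated at \(P\). Thus \(\nabla g=\Sigma_z^{1/2}(\nabla h-m)\). The function \(g\) is odd and homogeneous of degree one, and it satisfies \(\E[gG]=\E[\nabla g]=0\) and \(\E[g^2]=V\). Our estimates depend on the symmetric matrix
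\[
K=s\,\E\big[g\,G_1\,GG^T\big]=\begin{pmatrix}K_{11}&k^T\\ k&K'\end{pmatrix}.
\]
Since \(g\) is orthogonal to the linear functions, integration by parts in \(G_i\) and in \(G_1\), respectively, gives
\begin{equation}\label{eq:two-forms}
K_{ij}=s\,\E\big[\partial_i g\;G_1G_j\big]=sc\,\E\big[(\partial_1h-m_1)\,G_iG_j\big].
\end{equation}

\subsection{Estimates and derivatives}

\begin{lemma}\label{lem:K}
The following hold:
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{it:K1} \(\tr K=0\) and \(K\leq sc\,(1-m_1)\,I\);
\item\label{it:K2} \(K_{11}^2+3\abs{k}^2+3\norm{K'}^2\leq 6s^2V\);
\item\label{it:K3} \(\E\,\abs{\nabla' g}^2\leq 1-\abs{m}^2\) and \(\norm{K'}^2\leq s^2(1-\abs{m}^2)\);
\item\label{it:K4} \(3V\leq c^2(1-\abs{m}^2)\).
\end{enumerate}
\end{lemma}

\begin{proof}
The function \(gG_1\) is homogeneous of degree two. Integrating in polar coordinates, we find that \(\E[gG_1\abs{G}^2]=(n+2)\,\E[gG_1]=0\). So \(\tr K=0\). The upper bound in \ref{it:K1} follows from the last expression in \eqref{eq:two-forms}, because \(\partial_1h\leq1\).

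For \(2\leq i\leq j\leq n\), consider the Hermite polynomials
\[
G_1^3-3G_1,\qquad (G_1^2-1)G_j,\qquad G_1(G_iG_j-\delta_{ij}).
\]
They are mutually orthogonal, with squared norms \(6\), \(2\) and \(1+\delta_{ij}\). Their inner products with \(sg\) are \(K_{11}\), \(K_{1j}\) and \(K_{ij}\). Hence \ref{it:K2} is Bessel's inequality.

Since \(\abs{\nabla h}\leq 1\), we have \(\E\,\abs{\nabla h-m}^2\leq1-\abs{m}^2\). This gives the first part of \ref{it:K3}. The second part follows from \eqref{eq:two-forms} and Bessel's inequality for the orthonormal functions \(G_1G_j\) with \(j\geq2\).

Finally, \(g\) is odd and orthogonal to the linear functions, so its Hermite expansion starts in degree three. Therefore \(3V\leq\E\,\abs{\nabla g}^2\leq c^2\,\E\,\abs{\nabla h-m}^2\), which proves \ref{it:K4}.
\end{proof}

\begin{lemma}\label{lem:derivatives}
Let \(\xi\in\R^n\). The derivatives \(\dot m\) and \(\dot V\) with respect to \(z\) in the direction \(\Sigma_z^{-1/2}\xi\) are given by
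\[
\Sigma_z^{1/2}\dot m=K\xi,\qquad \dot V=s\,\E\big[g^2\,(G_1\ip{G}{\xi}-\xi_1)\big].
\]
If \(x\) is regular, then the derivatives with respect to \(x\) are given by
\[
\Sigma_z^{1/2}d_xm=\E\big[G\,dh(P)\big],\qquad d_xV=2\,\E\big[g\,dh(P)\big].
\]
\end{lemma}

\begin{proof}
By \eqref{eq:density}, the derivative of \(\log\gamma_z\) in the given direction, evaluated at \(P\), is \(s(G_1\ip{G}{\xi}-\xi_1)\). This function and \(\nabla g\) both have mean zero. Thus \(\Sigma_z^{1/2}\dot m=s\,\E[\nabla g\; G_1\ip{G}{\xi}]\), which equals \(K\xi\) by \eqref{eq:two-forms}. The formula for \(d_xm\) follows from the second expression for \(m\). When \(V\) is differentiated in either variable, the term containing the derivative of \(m\) vanishes, because \(\E[gP]=0\). This gives the other two formulas.
\end{proof}

\section{A retraction onto the hemisphere}\label{sec:retraction}

Theorems~\ref{thm:caps} and \ref{thm:all-domains} will be deduced from the following result. In it, \(\Jac F\) is the absolute value of the determinant of \(dF\) with respect to the metric of \(X\) and the spherical metric on \(B\).

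\begin{proposition}\label{prop:retraction}
Suppose that \(L=\sin\rho\) with \(\rho<\pi/2\). For every \(x\in X\) there is a unique point \(z=F(x)\in B\) such that
\begin{equation}\label{eq:fixed-point}
m(x,z)=\big(1+\tfrac12V(x,z)\big)\,z .
\end{equation}
The map \(F\colon X\to B\) is Lipschitz and fixes \(\partial X\). At almost every \(x\) we have \(\Jac F\leq 32\) and
\begin{equation}\label{eq:jacobian}
\Jac F\leq \exp\Big(\big(13\tan^2\rho-\tfrac{6}{13}(n+1)\big)\,V(x,F(x))\Big).
\end{equation}
\end{proposition}

We first study the linearization of \eqref{eq:fixed-point}. Put \(\alpha=1+V/2\) and \(\Omega(x,z)=\alpha z-m\). Since \(\Sigma_z^{1/2}z=se_1\), Lemma~\ref{lem:derivatives} shows that
\begin{equation}\label{eq:linearization}
\mathcal{A}:=\Sigma_z^{1/2}\,(D_z\Omega)\,\Sigma_z^{-1/2}=\alpha I-K+e_1w^T,
\end{equation}
where \(w=\tfrac12s^2\,\E[g^2(G_1G-e_1)]\).

\begin{lemma}\label{lem:determinant}
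If \(\Omega(x,z)=0\), then
\[
\det\mathcal{A}\geq\tfrac1{32}\qquad\text{and}\qquad\det\mathcal{A}\geq\exp\big(\tfrac{6}{13}\,nV-13s^2V\big).
\]
\end{lemma}

\begin{proof}
We have \(m=\alpha a e_1\). Put \(u=\tfrac12s^2V\) and \(\epsilon=sc(1-m_1)\). Both numbers are non-negative, and
\begin{equation}\label{eq:half}
\epsilon+u=sc(1-a)=\frac{a}{1+a}\leq\frac12 .
\end{equation}
By Lemma~\ref{lem:K}\ref{it:K1} we get \(K\leq(\frac12-u)I\). Hence the symmetric matrix \(A=\alpha I-K\) satisfies \(A\geq(\frac12+u)I\).

Next we estimate \(w\). With \(v=\tfrac12s^2\,\E[g^2G_1^2]\), we have \(w_1=v-u\). Integration by parts gives \(w'=s^2\,\E[gG_1\nabla'g]\). By the Cauchy--Schwarz inequality and Lemma~\ref{lem:K}\ref{it:K3}, and since \(\abs{m}\geq a\),
\begin{equation}\label{eq:w}
\abs{w'}^2\leq 2v\,s^2(1-\abs{m}^2)\leq 2v\,s^2(1-a^2)\leq 2v .
\end{equation}

Let \(A'=\alpha I-K'\) and \(\eta=(A')^{-1}k\), and note that \(\abs{\eta}\leq2\abs{k}\). Both \(A\) and \(\mathcal{A}\) map the vector \((1,\eta)\) to a multiple of \(e_1\), say to \(\sigma e_1\) and \(\tilde\sigma e_1\). Consequently,
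\[
\det A=\sigma\det A',\qquad\det\mathcal{A}=\tilde\sigma\det A'.
\]
We have \(\sigma=\ip{A(1,\eta)}{(1,\eta)}\geq(\frac12+u)(1+\abs{\eta}^2)\). Together with \eqref{eq:w}, this yields
\[
\tilde\sigma=\sigma+v-u+\ip{w'}{\eta}\geq\sigma-u-\tfrac12\abs{\eta}^2\geq\tfrac12 .
\]
It follows that
\begin{equation}\label{eq:schur}
\frac{\det A}{\det\mathcal{A}}=\frac{\sigma}{\tilde\sigma}\leq1+2u+\abs{\eta}^2\leq\exp\big(s^2V+4\abs{k}^2\big).
\end{equation}

We now use that \(\log(1-\lambda)\geq-\lambda-\lambda^2\) for all \(\lambda\leq\frac12\). Applied to the eigenvalues of the trace-free matrix \(K/\alpha\), it gives \(\log\det A\geq n\log\alpha-\norm{K}^2\). By Lemma~\ref{lem:K}\ref{it:K2},
\[
\norm{K}^2+4\abs{k}^2=K_{11}^2+6\abs{k}^2+\norm{K'}^2\leq12s^2V .
\]
So \eqref{eq:schur} implies that \(\log\det\mathcal{A}\geq n\log\alpha-13s^2V\). Lemma~\ref{lem:K}\ref{it:K4} and \(\abs{m}\geq a\) give \(V\leq\frac13\), and thus \(\log\alpha\geq V/(2+V/2)\geq\frac6{13}V\). This proves the second inequality.

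For the first, we apply the same bound on the logarithm to the eigenvalues of \(K'\), whose trace is \(-K_{11}\). We obtain
\[
\det\mathcal{A}\geq\tfrac12\det(I-K')\geq\tfrac12\exp\big(K_{11}-\norm{K'}^2\big).
\]
By \eqref{eq:half} we have \(s^2V\leq1\), so Lemma~\ref{lem:K}\ref{it:K2} shows that
\[
\norm{K'}^2-K_{11}\leq2-\tfrac13K_{11}^2-K_{11}\leq\tfrac{11}{4}.
\]
Since \(2\exp(11/4)<32\), the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:retraction}]
Fix \(x\in X\). If \(L<\abs{z}<1\), then \(\ip{\Omega(x,z)}{z}\geq\abs{z}^2-L\abs{z}>0\). Hence all zeros of \(\Omega(x,\cdot)\) lie in \(\{\abs{z}\leq L\}\), and this vector field has degree one on any slightly larger ball. By Lemma~\ref{lem:determinant}, every zero is non-degenerate and has index \(+1\). So there is exactly one zero \(F(x)\). If \(x\in\partial X\), then \(m(x,\cdot)=x\) and \(V(x,\cdot)=0\), and thus \(F(x)=x\).

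The map \(F\) has closed graph and takes values in a compact set, so it is continuous. Since \(D_z\Omega\) is continuous and is invertible along the graph, every point of \(X\) has a neighborhood in which
\begin{align*}
\abs{F(x)-F(x')}&\leq C\,\abs{\Omega(x,F(x))-\Omega(x,F(x'))}\\
&=C\,\abs{\Omega(x',F(x'))-\Omega(x,F(x'))}\leq C'd_X(x,x').
\end{align*}
As \(X\) is compact, \(F\) is Lipschitz.

Let \(x\) be a regular point at which \(F\) is differentiable, and let \(z=F(x)\). We differentiate the identity \(\Omega(x,F(x))=0\). By Lemma~\ref{lem:derivatives} and \eqref{eq:linearization},
\[
\mathcal{A}\,\Sigma_z^{1/2}\,dF=\E\big[Y\,dh(P)\big],\qquad\text{where }\ Y=G-s\,g\,e_1 .
\]
Since \(\E[gG]=0\), we have \(\det\E[YY^T]=1+s^2V\leq\exp(s^2V)\). Moreover, by \eqref{eq:pythagoras},
\[
\E\big[\abs{P}^2-h(P)^2\big]-n=s^2-\alpha^2s^2-V\leq-s^2V-V .
\]
Therefore, Lemma~\ref{lem:mass} gives
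\[
\Jac F=\abs{\det(\Sigma_z^{1/2}dF)}\leq\frac{\exp(-V/2)}{\det\mathcal{A}} .
\]
We have \(s\leq\tan\rho\), because \(\abs{z}\leq\sin\rho\). Both bounds on \(\Jac F\) now follow from Lemma~\ref{lem:determinant}.
\end{proof}

\section{Fillings of the equator}\label{sec:equator}

For the whole hemisphere we get a better constant by fixing \(\abs{z}\) and solving only for the direction of \(z\). In this section, \(n\geq6\), \(L=1\), and \(X\) is a filling of \(S^{n-1}\). Our aim is the following estimate.

\begin{proposition}\label{prop:equator}
We have \(\vol(X)\geq 0.42\,(n-1)^{-1/2}\vol(S^{n-1})\).
\end{proposition}

\subsection{Polar coordinates on a filling}
We fix \(a\in(0,1)\) by requiring that
\[
c^2=1+s^2=\frac n5 .
\]
For \(\theta\in S^{n-1}\) we use the notation of Section~\ref{sec:notation} with \(z=a\theta\) and \(e_1=\theta\). We set \(\delta=1-m_1\) and
\[
W(x,\theta)=\E\big[(n+s^2G_1^2)(1-\partial_1h)\big].
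\]
Since \(\partial_1h\leq1\), we have \(0\leq n\delta\leq W\). Integration by parts shows that
\begin{equation}\label{eq:W}
W=n+s^2-\frac1c\,\E\big[Q\,h(P)\big],\qquad Q=(n+s^2)G_1+s^2(G_1^3-3G_1).
\end{equation}
So \(W\) has the same regularity as \(m\). We consider the set
\[
Z=\big\{(x,\theta)\in X\times S^{n-1} : m(x,a\theta)\in\R\theta\ \text{ and }\ W(x,\theta)<\tfrac52\big\}.
\]
On \(Z\) we have
\begin{equation}\label{eq:on-Z}
m=(1-\delta)\theta,\qquad c^2\delta\leq\frac W5<\frac12,\qquad\abs{m}^2\geq1-2\delta>a^2 .
\end{equation}

\begin{lemma}\label{lem:unique}
For every \(x\in X\) there is at most one \(\theta\) with \((x,\theta)\in Z\).
\end{lemma}

\begin{proof}
We use a standard bound for the difference of two means in terms of the Hellinger affinity, and we include its proof. Suppose that \((x,\theta)\) and \((x,\tilde\theta)\) lie in \(Z\), and let \(\phi\) be the angle between \(\theta\) and \(\tilde\theta\). Let \(\gamma\), \(\tilde\gamma\) be the corresponding densities and \(m\), \(\tilde m\) the corresponding means of \(\nabla h\). Define \(\tau\in[0,\pi/2)\) by \(\cos\tau=\int\sqrt{\gamma\tilde\gamma}\). By \eqref{eq:density},
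\[
\cos^2\tau=\frac{1-a^2}{\det\big(I-\frac12a^2(\theta\theta^T+\tilde\theta\tilde\theta^T)\big)}=\frac{1-a^2}{1-a^2+\frac14a^4\sin^2\phi},
\]
and so \(\tan\tau=\frac12a^2c\sin\phi\).

The function \(\sqrt{\tilde\gamma}-\cos\tau\sqrt{\gamma}\) has norm \(\sin\tau\) in \(L^2(\R^n)\). Moreover, \(\int\abs{\nabla h-m}^2\gamma\leq1-\abs{m}^2\leq c^{-2}\) by \eqref{eq:on-Z}. Hence
\[
\Big|\int(\nabla h-m)\sqrt{\gamma\tilde\gamma}\,\Big|=\Big|\int(\nabla h-m)\sqrt{\gamma}\,\big(\sqrt{\tilde\gamma}-\cos\tau\sqrt{\gamma}\,\big)\Big|\leq\frac{\sin\tau}{c}.
\]
By symmetry, the same bound holds with \(\tilde m\) in place of \(m\) on the left. Subtracting the two integrals, we get
\[
\abs{m}\sin\phi\leq\abs{m-\tilde m}\leq\frac2c\tan\tau=a^2\sin\phi .
\]
Since \(\abs{m}>a\), this forces \(\sin\phi=0\) and \(m=\tilde m\). By \eqref{eq:on-Z}, \(\theta=\tilde\theta\).
\end{proof}

The condition \(m\in\R\theta\) says that the tangent vector field \(\theta\mapsto\ip{m}{\theta}\theta-m\) on \(S^{n-1}\) vanishes. By Lemma~\ref{lem:derivatives}, its derivative at a zero is the symmetric endomorphism
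\[
I-N,\qquad\text{where }\ N=\delta I+aK',
\]
of \(\theta^\perp\).

\begin{lemma}\label{lem:tangential}
At every point of \(Z\), the matrix \(I-N\) is positive definite and
\[
\log\det(I-N)\geq c^2\delta-1.2\,W-0.044\,W^2 .
\]
\end{lemma}

\begin{proof}
Put \(\kappa=W/5<\frac12\). By Lemma~\ref{lem:K}\ref{it:K1} and \eqref{eq:on-Z}, we have \(N\leq c^2\delta I\leq\kappa I\). Lemma~\ref{lem:K}\ref{it:K1} and \eqref{eq:two-forms} also show that
\[
\tr(aK')=-aK_{11}=s^2\,\E\big[(1-\partial_1h-\delta)G_1^2\big]=W-(n+s^2)\delta .
\]
Thus \(\tr N=W-c^2\delta\). Using Lemma~\ref{lem:K}\ref{it:K3}, we find that
\begin{align*}
\norm{N}^2&\leq(n-1)\delta^2+2\delta\big(W-(n+s^2)\delta\big)+s^2(2\delta-\delta^2)\\
&=2s^2\delta+2W\delta-(n+1+3s^2)\delta^2 .
\end{align*}
Since \(n\geq6\), we have \(n+1+3s^2\geq\frac54n\). So the last two terms add up to at most \(4W^2/(5n)\leq2W/n\). As \(\delta\leq W/n\), it follows that \(\norm{N}^2\leq2c^2W/n=2\kappa\).

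For all \(\lambda\leq\kappa\) we have \(\log(1-\lambda)\geq-\lambda-f(\kappa)\lambda^2\), where \(f(\kappa)=\sum_{j\geq0}\kappa^j/(j+2)\). The function \(f\) is convex on \([0,\frac12]\), with \(f(0)=0.5\) and \(f(\frac12)=4\log2-2<0.775\). Hence \(f(\kappa)\leq0.5+0.55\kappa\), and
\[
\log\det(I-N)\geq-\tr N-f(\kappa)\norm{N}^2\geq c^2\delta-W-\kappa-1.1\kappa^2. \qedhere
\]
\end{proof}

\subsection{The volume estimate}

\begin{proof}[Proof of Proposition~\ref{prop:equator}]
By Lemma~\ref{lem:unique}, \(Z\) is the graph of a map \(x\mapsto\theta(x)\) defined on some set \(U\subset X\). By Lemma~\ref{lem:tangential} and the implicit function theorem, \(U\) is open and this map is continuous. It is locally Lipschitz by the argument used for \(F\) in Section~\ref{sec:retraction}. We abbreviate \(W(x)=W(x,\theta(x))\) and consider
\[
\Phi\colon U\to S^{n-1}\times[0,\tfrac52),\qquad\Phi(x)=(\theta(x),W(x)).
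\]
By Lemma~\ref{lem:extension}\ref{it:b}, every \(x\in\partial X\) lies in \(U\) and satisfies \(\Phi(x)=(x,0)\).

We claim that \(\Phi\) is surjective. For \(t<\frac52\) the set \(Z\cap\{W\leq t\}\) is compact, and so is its projection to \(X\). Therefore the map that equals \((1-\frac25W)\theta\) on \(U\) and zero on \(X\setminus U\) is continuous. It sends \(X\) to the closed unit ball and is the identity on \(\partial X=S^{n-1}\). If it omitted a point, there would be a retraction of \(X\) onto \(\partial X\). This is impossible, as one sees from homology with coefficients in \(\mathbb{Z}/2\). The claim follows.

Now let \(x\in U\) be a regular point at which \(\Phi\) is differentiable. By Lemma~\ref{lem:derivatives} and \eqref{eq:W},
\[
(I-N)\,d\theta=\E\big[G'\,dh(P)\big],\qquad dW=-\frac1c\,\E\big[Q\,dh(P)\big]+\ip{\nabla_\theta W}{d\theta}.
\]
The last term does not affect the determinant of \(d\Phi\). We apply Lemma~\ref{lem:mass} with \(Y=(-Q/c,G')\). The components of \(Y\) are orthogonal, so
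\[
\det\E[YY^T]=\frac{(n+s^2)^2+6s^4}{c^2}=8.4\,n-24+\frac{35}{n}\leq8.4\,(n-1).
\]
Moreover, by \eqref{eq:pythagoras},
\[
\E\big[\abs{P}^2-h(P)^2\big]-n\leq s^2-c^2(1-\delta)^2\leq-1+2c^2\delta .
\]
In combination with Lemma~\ref{lem:tangential}, this shows that
\[
\Jac\Phi\leq\sqrt{8.4\,(n-1)}\,\exp\big(-\tfrac12+1.2\,W+0.044\,W^2\big)
\]
with respect to the product metric on the target. Since \(\Phi\) is surjective, the area formula gives
\[
\vol(X)\geq\frac{\sqrt{e}\,\vol(S^{n-1})}{\sqrt{8.4\,(n-1)}}\int_0^{5/2}\exp\big(-1.2\,t-0.044\,t^2\big)\,dt .
\]
Using \(\exp(-0.044\,t^2)\geq1-0.044\,t^2\), we see that the integral is at least
\[
\frac{1-e^{-3}}{1.2}-\frac{2\cdot0.044}{1.2^3}>0.74 .
\]
As \(0.74\sqrt{e/8.4}>0.42\), the proof is complete.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:all-domains}]
After a rotation, \(D\subset\{\abs{z}\leq\sin\rho\}\) for some \(\rho<\pi/2\). Let \(F\colon X\to B\) be the map from Proposition~\ref{prop:retraction}. The degree modulo two of a map \(X\to\R^n\) at a point outside the image of \(\partial X\) depends only on the boundary values, being their winding number modulo two. Since \(F\) fixes \(\partial X=\partial D\), this degree equals one at every interior point of \(D\). Hence \(D\subset F(X)\). By the area formula,
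\begin{equation}\label{eq:area}
\vol(D)\leq\int_B\#F^{-1}(z)\,d\!\vol(z)=\int_X\Jac F\,d\!\vol ,
\end{equation}
where \(B\) carries the spherical volume. The right-hand side is at most \(32\vol(X)\).
\end{proof}

The last step of the next proof is a version of the Lipschitz-volume rigidity arguments in \cite{bcg, bi-flat}.

\begin{proof}[Proof of Theorem~\ref{thm:caps}]
We may assume that the given ball is centered at the pole. Since \(\frac{13}{30}<\frac6{13}\), the coefficient of \(V\) in \eqref{eq:jacobian} is negative. So \(\Jac F\leq1\) almost everywhere, and \eqref{eq:area} gives \(\vol(D)\leq\vol(X)\).

Suppose that equality holds. Then \(\Jac F=1\) almost everywhere. Moreover, almost every point of \(D\) has exactly one preimage, and almost every point of \(B\setminus D\) has none. In particular, \(F\) preserves the volume of open sets. By \eqref{eq:jacobian} and continuity, \(V(x,F(x))=0\) for all \(x\). In view of \eqref{eq:fixed-point}, this means that \(h_x=\ip{F(x)}{\cdot\,}\). By Lemma~\ref{lem:extension}\ref{it:c}, the function \(x\mapsto d(F(x),q)\) is therefore \(1\)-Lipschitz for every \(q\in S^{n-1}\). Every geodesic segment in the open hemisphere extends to a minimizing geodesic that ends on the equator. It follows that \(F\) is \(1\)-Lipschitz with respect to \(d\). As \(\Jac F=1\), the differential of \(F\) is a linear isometry almost everywhere.

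Let \(x\neq x'\) lie in a sufficiently small neighborhood of an interior point of \(X\), and put \(r=d_X(x,x')/2\). The open balls of radius \(r\) about \(x\) and \(x'\) are disjoint, and each has volume at least \(\frac34\omega_nr^n\). Their images lie in a spherical ball of radius \(R=r+d(F(x),F(x'))\), which has volume at most \(\omega_nR^n\). Hence
\[
d(F(x),F(x'))\geq\big((3/2)^{1/n}-1\big)\,r .
\]
Thus \(F\) is locally bi-Lipschitz on the interior of \(X\), and it is open there by invariance of domain. Its local inverses are Lipschitz and their differentials are isometries almost everywhere, so they are locally \(1\)-Lipschitz. Therefore \(F\) is a local isometry on the interior of \(X\).

Since \(F\) is open on the interior of \(X\), the count of preimages above shows that it is injective there and takes values in the interior of \(D\). It is onto the interior of \(D\), because \(D\subset F(X)\) and \(F(\partial X)=\partial D\). So \(F\) is a Riemannian isometry between the interiors. By continuity it is an isometry from \(X\) onto \(D\) with its intrinsic metric.
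\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
The upper bound holds because \(S^n_+\) is a filling of its boundary. Let \(X\) be any filling of \(S^{n-1}\). Since \(\cos t\leq\exp(-t^2/2)\) on \([0,\pi/2]\),
\[
\vol(S^n_+)=\vol(S^{n-1})\int_0^{\pi/2}\cos^{n-1}t\,dt\leq\vol(S^{n-1})\sqrt{\frac{\pi}{2(n-1)}} .
\]
As \(\frac13\sqrt{\pi/2}<0.42\), the lower bound follows from Proposition~\ref{prop:equator} if \(n\geq6\).

For \(n\leq5\) the Euclidean bound suffices. Indeed, the coordinate functions of \(S^{n-1}\subset\R^n\) extend to \(1\)-Lipschitz functions on \(X\). The resulting map \(X\to\R^n\) has Jacobian at most one and its image contains the unit ball, so \(\vol(X)\geq\omega_n\). For \(n=2,3,4,5\), the ratio \(\omega_n/\vol(S^n_+)\) equals
\[
\frac12,\qquad\frac{4}{3\pi},\qquad\frac38,\qquad\frac{16}{15\pi},
\]
and each of these numbers exceeds \(\frac13\).
\end{proof}

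\begin{proof}[Proof of Corollary~\ref{cor:constant}]
By Theorem~\ref{thm:third},
\[
C_n\geq\frac13\cdot\frac{\vol(S^n_+)}{\vol(S^{n-1})}\cdot\vol(S^{n-1})^{-1/(n-1)} .
\]
By Stirling's formula, the second factor is asymptotic to \(\sqrt{\pi/(2n)}\) and the third to \(\sqrt{n/(2\pi e)}\). So the right-hand side tends to \(1/(6\sqrt{e})\).
\end{proof}

\end{document}
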